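\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cK}{\mathscr K}
\newcommand{\cM}{\mathscr M}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\cS}{\mathscr S}
\newcommand{\bJ}{\bar J}
\newcommand{\tS}{\tilde S}
\newcommand{\tX}{\tilde X}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\sExt}{\underline{\mathrm{Ext}}}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
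\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Genus One Fibrations with Arbitrary Fibers]{Derived Categories of Genus One Fibrations with Arbitrary Singular Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a minimal equidimensional genus one fibration with smooth total space, of any dimension and with any singular or multiple fibers, is derived equivalent to a sheaf of orders on its relative Jacobian. We then study when the order can be traded for a Brauer class on a crepant resolution. For threefolds we obtain a necessary and sufficient condition for the conclusion of C\u ald\u araru's theorem.
\end{abstract}

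\maketitle

\section{Introduction}

A curve of genus one over a field is derived equivalent to its Jacobian, twisted by the Brauer class $\alpha$ which obstructs the existence of a Poincar\'e bundle. C\u ald\u araru \cite[Theorem 5.1]{Cal} extended this equivalence across the singular fibers of a \emph{generic} elliptic threefold $X\to S$. Such a fibration is flat and has local sections, and its fibers are integral except for finitely many of type $I_2$. Its relative Jacobian $J$ has ordinary double points, and the theorem says that $\D(X)\cong\D(\bJ,\alpha)$ for every small resolution $\bJ$ of $J$.

Related equivalences are known when the moduli problem is fine \cite{BM}, for integral fibers \cite{BK,Ari}, and for Tate--Shafarevich twists of fibrations which already carry a suitable Poincar\'e sheaf \cite{DP,BB,HS}. For intersections of two quadrics there is a description by Clifford algebras \cite{Kuz}.

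Here we remove the restrictions on the type of the singular fibers, on the discriminant, on the base and on the dimension. The statement about $\D(\bJ,\alpha)$ becomes false in this generality. We prove a noncommutative version which always holds, and we use it to find out when the original statement is true.

\subsection{}
By a \emph{minimal genus one fibration} we mean a projective surjection $f:X\to S$ of quasi-projective complex varieties such that:
\begin{enumerate}
\item $X$ is smooth, of dimension $n\geq2$, and $S$ is normal;
\item the generic fiber $X_K$, where $K=\C(S)$, is a geometrically connected curve of genus one;
\item all fibers have dimension one, and $K_X$ has degree zero on their components.
\end{enumerate}
We fix such a fibration. Its fibers may be reducible, non-reduced or multiple, in any codimension, and $f$ need not be flat.

\medskip\noindent
{\bf Theorem \ref{thm:order}.}
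{\em There are a normal model $J\to S$ of the Jacobian of $X_K$, with a section and irreducible fibers, a maximal Cohen--Macaulay order $\cA$ on $J$ of global dimension $n$, and an $S$-linear equivalence
\[ \D(X)\cong\D(J,\cA). \]}

Thus $X$ is derived equivalent to a twisted noncommutative crepant resolution of its Jacobian. When $S$ is smooth and there are no multiple fibers in codimension one, $J$ is the minimal Weierstrass model.

\subsection{}
Two conditions govern the passage from $\cA$ to a commutative resolution. We call $f$ \emph{locally soluble} if it has a rational section over some \'etale neighborhood of each point of $S$. Equivalently, $X_K$ belongs to the Tate--Shafarevich group of \cite{DG}. Borrowing a term from \cite{Sko}, we call $f$ \emph{split} if its fiber over each point of codimension one has a geometrically irreducible component of multiplicity one. Generic elliptic threefolds have both properties.

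\medskip\noindent
{\bf Theorem \ref{thm:twisted}.}
{\em Let $f$ be locally soluble, of any dimension, and let $\bJ\to J$ be any crepant resolution. There is an $S$-linear equivalence $\D(X)\cong\D(\bJ,\beta)$ for some $\beta\in\Br(\bJ)$ if and only if $f$ is split. In that case $\alpha$ extends to $\bJ$, and one can take $\beta=\alpha$.}

\medskip
For threefolds the answer is complete.

\medskip\noindent
{\bf Theorem \ref{thm:three}.}
{\em Let $n=3$. Then $\D(X)$ is $S$-linearly equivalent to a twisted derived category of some smooth proper model of the Jacobian if and only if $f$ is locally soluble and split. In that case $J$ has crepant resolutions, and $\D(X)\cong\D(\bJ,\alpha)$ for all of them.}

\medskip
For threefolds we can also allow surfaces in the fibers (Corollary \ref{cor:nonflat}). We do not treat fibers of dimension greater than one when $n\geq4$. In those dimensions the existence of $\bJ$ is a real hypothesis (\ref{ex:four}).

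\subsection{}
Since local sections are not available, we do not start from a moduli space. We construct $J$ and $\cA$ together from the spherical twist along $f^*$, which ought to correspond to tensoring with the zero section of $J$. The idea of getting an order from iterated twists is due to Polishchuk \cite{Pol}, following van Roosmalen; he attaches a graded algebra to a pair of $1$-spherical objects, and over a field an order on a curve. The further steps needed here are the identification of the center over the whole base (Lemma \ref{lem:C}) and the passage to an Azumaya algebra on $\bJ$ (Proposition \ref{prop:extend}).

Section \ref{sec:local} reduces to flat fibrations over an orbifold and introduces the twist. In Section \ref{sec:jac} we construct $J$ and $\cA$, and in Section \ref{sec:equiv} we prove Theorem \ref{thm:order}. Section \ref{sec:res} deals with crepant resolutions. The last section contains the converse statements, the results on threefolds, and examples.

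\medskip\noindent
\textbf{Conventions.}
We write $\D$ for the bounded derived category of coherent sheaves or right modules. An \emph{order} is a torsion-free coherent sheaf of algebras which is generically central simple. An $S$-linear functor is one given by a kernel on the fiber product over $S$, or equivalently an $S$-linear functor of enhanced categories \cite{BFN}. Natural transformations are morphisms of kernels. Resolutions and smooth models are algebraic spaces, and need not be projective. An open set is \emph{big} if its complement has codimension at least two.

\section{The local picture}\label{sec:local}

\subsection{}
Fix a smooth very ample divisor $D\subset X$ which is finite over $S$, and let $d$ be its degree over $S$. A general hypersurface section of degree $k\geq\dim S$ will do, because containing a given curve imposes at least $k+1$ conditions.

For a prime divisor $\Gamma\subset S$, let $m_\Gamma$ be the greatest common divisor of the multiplicities in the fiber over its generic point. We shall reduce to the case
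\begin{equation}\tag{$*$}
S\text{ is smooth, and }m_\Gamma=1\text{ for all }\Gamma.
\end{equation}
The reduction uses the following theorem: \emph{a normal complex variety which is the image of a smooth one under a finite surjection has quotient singularities}. For surfaces this is due to Brieskorn \cite{Bries}, and in general it is a recent result of Liu \cite{Liu}. The latter is not needed anywhere below if $n\leq3$ or if $f$ already satisfies $(*)$.

\begin{proposition}\label{prop:orbifold}
The map $f$ factors through a smooth Deligne--Mumford stack $\cS$ with coarse space $S$ and trivial generic stabilizer. \'Etale locally on $S$ we have $\cS=[\tS/G]$, where the finite group $G$ acts freely on $\tX=X\times_{\cS}\tS$, and $\tX\to\tS$ satisfies $(*)$. If $f$ satisfies $(*)$, then $\cS=S$. If $f$ is locally soluble, then it satisfies $(*)$.
\end{proposition}

\begin{proof}
Replace $S$ by its henselization at a closed point. Call a connected normal finite cover $\tS\to S$ \emph{admissible} if the normalization $\tX$ of the dominant component of $X\times_S\tS$ is \'etale over $X$. A connected component of $D$ is regular and strictly henselian. It therefore lifts to $\tX$ and maps finitely onto $\tS$. Hence $\tS$ has quotient singularities, and degree at most $d$ over $S$. Admissible covers are closed under composita and conjugation. So there is a largest one, $\tS$, and it is Galois, with group $G$.

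Since $f$ is equidimensional, purity of the branch locus allows us to test admissibility in codimension one on the base. By maximality, $\tS$ has no nontrivial cover which is \'etale in codimension one. Being a quotient singularity, it is smooth. If a prime divisor $\{h=0\}\subset\tS$ had multiplicity $m>1$, adjoining $h^{1/m}$ would give a larger admissible cover, by Abhyankar's lemma. Thus $\tX\to\tS$ satisfies $(*)$, and the ramification index of $\tS\to S$ along each $\Gamma$ is $m_\Gamma$.

Spread these covers out to \'etale neighborhoods. Any two have the same ramification indices, so their normalized fiber product over $S$ is \'etale over both, again by Abhyankar's lemma and purity. The resulting \'etale groupoid defines $\cS$, as in \cite[2.8]{Vis}. The covers $\tX$ define $X\to\cS$.

If $(*)$ holds, then $G=1$ by purity. If $f$ has a rational section over the henselization, its closure defines a line bundle on $X$. The pull-back of this bundle has degree one on the closed fiber of the flat map $\tX\to\tS$. As $G$ acts freely, this degree is divisible by $|G|$, so $G=1$.
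\end{proof}

\subsection{}
We call a coherent sheaf $E$ on $X$ \emph{semistable} if it is supported on finitely many closed fibers, $\chi(E)=0$, and $\chi(E')\leq0$ for all $E'\subset E$. Such sheaves are pure of dimension one. They form an abelian category of finite length, whose simple objects are called \emph{stable}. A stable sheaf has only scalar endomorphisms, so it lives on a scheme-theoretic fiber. A sheaf supported on a closed fiber which is \emph{acyclic}, meaning that $\R\Gamma(E)=0$, is semistable.

From now on, until \ref{sub:stack}, we assume $(*)$. In particular $f$ is flat.

\begin{lemma}\label{lem:fibers}
There is a line bundle $L$ on $S$ with $\omega_{X/S}\cong f^*L$ and $R^1f_*\cO_X\cong L^{-1}$. The structure sheaf of every closed fiber $F$ is stable, and all other stable sheaves are acyclic.
\end{lemma}

\begin{proof}
The class $K_{X/S}$ is represented by a vertical divisor. By Zariski's lemma it is a rational multiple of the fiber over each $\Gamma$, and the multiple is an integer because $m_\Gamma=1$. This gives $L$. Koll\'ar's isomorphism $R^1f_*\omega_X\cong\omega_S$ \cite[7.6]{Kol1} gives the second formula. By base change, $h^0(\cO_F)=h^1(\cO_F)=1$ and $\omega_F\cong\cO_F$.

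A nonzero proper ideal $I\subset\cO_F$ has $H^0(I)=0$ and $H^1(I)^\vee=\Hom(I,\cO_F)\neq0$. So $\cO_F$ is stable. A nonzero section of a stable sheaf $E$ on $F$ is a nonzero map $\cO_F\to E$ between stable sheaves, hence an isomorphism.
\end{proof}

\subsection{}
Define the functor $T$ by the triangle
\begin{equation}\label{eq:T}
f^*\R f_*E\to E\to TE.
\end{equation}
Its kernel on $Z=X\times_SX$ is $I_\Delta[1]$, where $\Delta$ is the diagonal. The cone of $\id\to\R f_*f^*$ is the equivalence $L^{-1}[-1]\otimes-$. The left adjoint of $f^*$ is $L\otimes\R f_*[1]$, and this equivalence carries it to the right adjoint. So $f^*$ is spherical, and $T$ is an autoequivalence \cite{Add,AL}.

Taking left adjoints in \eqref{eq:T} gives a triangle
\begin{equation}\label{eq:Tinv}
T^{-1}E\xrightarrow{\ z\ }E\to f^*(L\otimes\R f_*E)[1],
\end{equation}
whose second arrow is the unit of adjunction. Taking right adjoints in $Tf^*\cong f^*(L^{-1}\otimes-)$ gives
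\begin{equation}\label{eq:push}
\R f_*T^{-1}\cong L\otimes\R f_*.
\end{equation}

\section{The relative Jacobian}\label{sec:jac}

\subsection{}\label{sub:generic}
Let $M=f_*\cO_D$, a vector bundle of rank $d$. For $k\geq0$ put $P_k=T^{-k}\cO_D$, and let $\cK_k$ be the kernel of $T^{-k}$ on $Z$. By \eqref{eq:Tinv}, \eqref{eq:push} and induction, $P_k$ and $\cK_k$ are sheaves. Define graded $\cO_S$-algebras
\[
A=\bigoplus_{k\geq0}f_*\sHom_X(P_k,\cO_D),\qquad
C=\bigoplus_{k\geq0}f_*\sHom_Z(\cK_k,\cO_\Delta),
\]
with product $ab=a\circ T^{-k}(b)$ for $a$ of degree $k$. Their graded pieces are coherent and torsion-free. Evaluating a natural transformation on $\cO_D$ gives a homomorphism $C\to A$, and $z$ is a section of $C_1$.

Over $\bar K$, Mukai's equivalence for an elliptic curve takes $\cO$ to a shift of the skyscraper at the origin $\sigma$, and $\cO_D$ to a vector bundle $V$ of rank $d$. It turns $\id\to T$ into multiplication by the canonical section of $\cO(\sigma)$; see \cite[Section 3]{ST}. Therefore
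\[
C_k\otimes\bar K=H^0(\cO(k\sigma)),\qquad A_k\otimes\bar K=H^0(\sEnd(V)(k\sigma)).
\]
By torsion-freeness, identities can be checked over $\bar K$. It follows that $C$ is commutative and that its image is central in $A$. It also follows that all the maps $T^{-k}\to T^{1-k}$ obtained from $\id\to T$ by composing with powers of $T$ coincide with $z$.

In the next two lemmas $S=\Spec R$ and $L$ is trivial. By \eqref{eq:push} we may identify $\R f_*T^{-k}$ with $\R f_*$. Applying $\R f_*$ to morphisms then gives compatible homomorphisms of graded rings
\[ \lambda:A\to\End_R(M)[u],\qquad\lambda:C\to R[u],\qquad \deg u=1. \]

\begin{lemma}\label{lem:C}
The element $z$ is regular in $C$, and $\lambda$ induces an isomorphism $C/zC\cong R[u^2,u^3]$.
\end{lemma}

\begin{proof}
Put $W_k=\Ext^1_Z(\cK_k,\cO_\Delta)$. The triangle \eqref{eq:T} gives an exact sequence $0\to\cO_Z\to\cK_k\to\cK_{k-1}\to0$, and so
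\[
0\to C_{k-1}\xrightarrow{z}C_k\xrightarrow{\lambda}R\xrightarrow{\partial_k}W_{k-1}\to W_k\to H^1(\cO_X)\cong R.
\]
We must show that $\partial_1$ is injective and that $\partial_k=0$ for $k\geq2$.

The local-to-global spectral sequence gives
\[ 0\to H^1(\cO_X)\to W_0\to\Hom(\Omega_{X/S},\cO_X)\to0. \]
Let $v$ be the vertical vector field which is the image of $\partial_1(1)$. By \eqref{eq:Tinv}, the sequence for $\cK_1$ is dual to the one defining $I_\Delta$. Near a point of $\Delta$ where $f$ is smooth, it is thus $0\to\cO\to\cO(\Delta)\to\cO_\Delta(\Delta)\to0$. Hence $v$ does not vanish at such points.

Any vertical vector field equals $hv$ for some $h\in K$. A non-multiple Kodaira fiber has a component of multiplicity one, so every fiber in codimension one contains smooth points of $f$. Thus $h$ has no poles, and $h\in R$. We conclude that
\[ W_0=H^1(\cO_X)\oplus R\,\partial_1(1)\cong R^2. \]
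So $\partial_1$ is injective. Moreover $W_1$ is an extension of a submodule of $R$ by $R$, and is torsion-free.

Let $k\geq2$, and assume that $W_{k-1}$ is torsion-free. By \ref{sub:generic} the rank of $C_k$ exceeds that of $C_{k-1}$. So $\partial_k$ vanishes generically, hence vanishes. The exact sequence now shows that $W_k$ is torsion-free, and the induction continues.
\end{proof}

The next lemma is the analogue for $\cO_D$ of a computation in \cite{Pol}.

\begin{lemma}\label{lem:A}
For $k\geq1$ we have $\R\Hom(P_k,P_0)=A_k$. The element $z$ is regular in $A$, and $\lambda$ identifies $(A/zA)_k$ with a subbundle of $\End(M)$, equal to $\End(M)$ for $k\geq2$.
\end{lemma}

\begin{proof}
The sequence $0\to f^*M\to P_k\to P_{k-1}\to0$ gives
\[
0\to A_{k-1}\xrightarrow{z}A_k\xrightarrow{\lambda}\End(M)\to\Ext^1(P_{k-1},P_0)\to\Ext^1(P_k,P_0)\to0.
\]
It also shows that the higher Ext groups do not depend on $k$. They vanish for $k=0$, as $D$ is an affine Cartier divisor.

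The map $\Ext^1(\cO_D,\cO_X)\to\Ext^1(\cO_D,\cO_D)=H^0(\cO_D(D))$ is bijective. Every morphism $\cO_D\to\cO_X[1]$ factors through the unit in \eqref{eq:Tinv}. Hence for $k=1$ the connecting map is a surjection onto the projective $R$-module $H^0(\cO_D(D))$. This proves the assertions for $k\geq1$. In degree zero, $M\to\End(M)$ is split by evaluation at $1$.
\end{proof}

\subsection{}
Define $p:J=\Proj_SC\to S$. Let $\sigma\subset J$ be the locus $z=0$, and let $\cA$ be the sheaf of algebras associated to $A$.

\begin{proposition}\label{prop:JA}
The map $p$ is a Weierstrass fibration with zero section $\sigma$, and $J$ is normal. The sheaf $\cA$ is a maximal Cohen--Macaulay order of rank $d^2$. It is Azumaya on the smooth locus of $J$, and $\cA|_\sigma\cong\sEnd(M)$.
\end{proposition}

\begin{proof}
Locally choose $x\in C_2$ and $y\in C_3$ with $\lambda(x)=u^2$ and $\lambda(y)=u^3$. By Lemma \ref{lem:C}, $C$ is free over $R[z,x]$ with basis $1,y$. After completing the square and the cube,
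\[ C=R[z,x,y]/(y^2-x^3-axz^4-bz^6). \]
So $J$ is a Weierstrass fibration, and $\cO_J(1)=\cO_J(\sigma)$ is invertible. Its generic fiber is smooth by \ref{sub:generic} and all its fibers are reduced, so $J$ is normal.

By Lemma \ref{lem:A} and the graded Nakayama lemma, $A$ is finite over $C$. Lemma \ref{lem:A} also shows that $A$ is flat over $R$ and that $\cA|_\sigma=\sEnd(M)$. Its description of $A/zA$ survives restriction to a point $s\in S$, and $\End(M_s)[u]$ is torsion-free over $\C[u]$. Hence $\cA|_{J_s}$ is torsion-free, and $\cA$ is maximal Cohen--Macaulay.

On the smooth locus of $J$, therefore, $\cA$ is locally free. It fails to be Azumaya exactly along the divisor of the determinant of $\cA\otimes\cA^{\mathrm{op}}\to\sEnd(\cA)$. This divisor misses the generic fiber by \ref{sub:generic}, and it misses $\sigma$. As the fibers of $p$ are irreducible, it is empty.
\end{proof}

\section{The derived equivalence}\label{sec:equiv}

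\subsection{}
We now prove the first main result, in a more precise form.

\begin{theorem}\label{thm:order}
Let $f:X\to S$ be any minimal genus one fibration. There is a normal variety $J$, projective over $S$, with a section and irreducible one-dimensional fibers, whose generic fiber is the Jacobian of $X_K$. It carries a maximal Cohen--Macaulay order $\cA$, locally of global dimension $n$, and there is an $S$-linear equivalence
\[ \D(X)\cong\D(J,\cA) \]
which identifies semistable sheaves with $\cA$-modules of finite length.

If $(*)$ holds, then $J$ is the minimal Weierstrass model and has canonical singularities, and on its smooth locus $\cA$ is an Azumaya algebra whose class extends $\alpha$.
\end{theorem}

\subsection{}
We continue to assume $(*)$. For a complex $E$ with quasi-coherent cohomology, choose a K-injective resolution $I^\bullet$. Then $\bigoplus_{k\geq0}f_*\sHom(P_k,I^\bullet)$ is a complex of graded right $A$-modules. Let $\Phi(E)$ be the associated complex of $\cA$-modules. The functor
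\[ \Phi:\D_{\mathrm{qc}}(X)\to\D_{\mathrm{qc}}(J,\cA) \]
between unbounded derived categories is $S$-linear. It commutes with \'etale base change, and with direct sums because the $P_k$ are perfect. By descent, to prove that it is an equivalence we may assume that $S=\Spec R$ and that $L$ and $M$ are trivial.

For any $k$, the objects $P_k$ and $P_{k+1}$ generate $\D(X)$ as a thick subcategory. Indeed, the subcategory they generate contains $f^*M$. So it contains $\cO_X$ and all the $P_j$, including $\cO_D$. Since $D$ is affine, it contains every $\cO_D(jD)$. It thus contains all powers of the ample line bundle $\cO_X(D)$, and these generate.

By Lemma \ref{lem:A}, $\R\Hom(P_k,P_j)=A_{k-j}$ for $k>j$. Hence $\Phi(P_j)=\cA(-j)$, and $\Phi$ induces the natural map
\[ \R\Hom(P_k,P_j)=A_{k-j}\to\R\Gamma(J,\cA(k-j)). \]
By Serre's theorems this is an isomorphism for $j\in\{0,1\}$ and $k\gg0$. By the preceding paragraph, $\Phi$ is fully faithful on $\D(X)$. Its image consists of compact objects and contains the generators $\cA(-j)$, $j\geq0$. So $\Phi$ is an equivalence of the unbounded categories.

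Suppose that $\Phi(E)$ is bounded and coherent. Then $\R\Hom(P,E)$ is bounded and coherent over $R$ for every perfect $P$. Since $X$ is projective over $R$, Beilinson's resolution shows that $E\in\D(X)$. Thus $\Phi$ restricts to an equivalence $\D(X)\cong\D(J,\cA)$.

\subsection{}
The equivalence in the theorem is $\Phi[1]$. We compute its effect on stable sheaves.

If $E$ is an acyclic sheaf supported on a closed fiber, then $z:T^{-1}E\to E$ is invertible. So $\R\Hom(P_k,E[1])=H^0(E\otimes\cO_D(D))$ for all $k$. Thus $\Phi(E)[1]$ is a module of finite length, supported away from $\sigma$.

If $E=\cO_F$ with $F=X_s$, adjunction gives $\R\Hom(P_k,E[1])=M_s^\vee$. Here $z$ acts as zero, because $f^*\R f_*E\to E$ splits. So $\Phi(E)[1]$ is the unique simple module at the point $\sigma(s)$.

Conversely, let $\Phi(E)[1]$ be a simple module supported away from $\sigma$. By $S$-linearity, $E$ is supported on a closed fiber. The object $\Phi(f^*M)$ is locally a shift of the cone of $z:\cA(-1)\to\cA$, which is supported on $\sigma$. Hence $\R f_*E=0$. Since the fibers have dimension one, every cohomology sheaf of $E$ is acyclic. The functor $\Phi[1]$ takes nonzero acyclic sheaves to nonzero modules, so $E$ is a sheaf.

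By Lemma \ref{lem:fibers} and passage to extensions, semistable sheaves correspond exactly to modules of finite length.

\subsection{}
Ext groups between sheaves on $X$ vanish in degrees above $n$. For stable $E$, the sheaf $E\otimes\omega_X$ is stable and $\Ext^n(E,E\otimes\omega_X)\neq0$. So every simple $\cA$-module has projective dimension $n$, and $\cA$ is locally of global dimension $n$.

Stafford and Van den Bergh \cite{SVdB} prove that if a finitely generated $\C$-algebra is finite over its center and all its simple modules have the same finite projective dimension, then the center has rational singularities. The center of $\cA$ is $\cO_J$, by normality, and $J$ is Gorenstein. Hence $J$ has canonical singularities. In particular it is a minimal Weierstrass model.

Restrict to an open set $U\subset S$ over which $f$ and $p$ are smooth. The kernel of the inverse of $\Phi[1]$ is a twisted complex on $X_U\times_UJ_U$. Its restrictions to the points of $J_U$ are the line bundles of degree zero on the fibers, each occurring once. So it is a twisted line bundle, and the induced map $J_U\to\Pic^0(X_U/U)$ is bijective, hence an isomorphism. Thus the kernel is a twisted Poincar\'e bundle, and the class of $\cA$ is the obstruction class $\alpha$.

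\subsection{}\label{sub:stack}
We now drop the assumption $(*)$. All the constructions above commute with \'etale base change, so they apply to the map $X\to\cS$ of Proposition \ref{prop:orbifold}. We get a Weierstrass fibration $p:\cJ\to\cS$, an order $\cA'$ on $\cJ$, and an equivalence $\D(X)\cong\D(\cJ,\cA')$. Let $\pi:\cJ\to J$ be the coarse space. Locally $J$ is the quotient of a Weierstrass fibration by $G$, so it has the stated geometric properties. Put
\[ \cA=\pi_*\sEnd_{\cA'}(\cA'\otimes p^*M). \]
Locally this is the sheaf of invariants of a maximal Cohen--Macaulay sheaf, so it is maximal Cohen--Macaulay.

On a chart $\tS$, the group $G$ acts freely on the preimage of $D$ in $\tX$. The fiber of $M$ at the center of the chart is therefore a multiple of the regular representation. It follows that $\cA'\otimes p^*M$ is, locally on $J$, a projective generator for the $G$-equivariant $\cA'$-modules. By Morita theory, coherent $\cA'$-modules and coherent $\cA$-modules form equivalent categories.

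Finally, a sheaf on $X$ is semistable if and only if its pull-back to $\tX$ is, by uniqueness of the Harder--Narasimhan filtration. The statements on modules of finite length and on global dimension follow. This proves Theorem \ref{thm:order}. \qed

\section{Twisted sheaves on crepant resolutions}\label{sec:res}

\subsection{}
If $f$ is locally soluble, then $(*)$ holds and $J$ is the minimal Weierstrass model.

\begin{theorem}\label{thm:twisted}
Let $f$ be locally soluble, and let $\bJ\to J$ be a crepant resolution. There is an $S$-linear equivalence $\D(X)\cong\D(\bJ,\beta)$ for some $\beta\in\Br(\bJ)$ if and only if $f$ is split. In that case $\alpha$ extends to $\bJ$, and the twisted Poincar\'e bundle extends to a family of semistable sheaves, flat over $\bJ$, which induces an equivalence $\D(\bJ,\alpha)\cong\D(X)$.
\end{theorem}

This section proves sufficiency; necessity is part of Proposition \ref{prop:necessary}. We write $\rho:Y\to J$ for the resolution, and $g=p\rho$. Being crepant, $\rho$ is an isomorphism over the smooth locus of $J$.

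\subsection{}\label{sub:artin}
We shall use a standard fact, due to Artin (compare \cite[III, Section 3]{GrBr}). Let $Y$ be proper, with fibers of dimension at most one, over a strictly henselian excellent local $\Q$-algebra. Then line bundles on the closed fiber lift to $Y$, so $Y$ is projective. By the Kummer sequence and proper base change it follows that $H^2(Y,\mathbf G_m)$ has no torsion. In particular $\Br(Y)=0$.

\begin{lemma}\label{lem:equidim}
If $f$ is locally soluble, the fibers of $g$ have dimension one.
\end{lemma}

\begin{proof}
\'Etale locally on $S$, the spaces $X$ and $Y$ are birational over $S$ and have trivial canonical bundles. Regular $n$-forms are birational invariants, so the same form $\eta$ generates $\omega_X$ and $\omega_Y$. Suppose a closed fiber $Y_s$ has a component of dimension at least two. Blowing up its generic point gives a divisorial valuation at which $\eta$ has order at most $n-3$. The center of this valuation on $X$ lies in the curve $X_s$. So $\eta$ has order at least $n-2$, a contradiction.
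\end{proof}

\subsection{}
The next two statements are proved for an arbitrary Weierstrass fibration $J\to S$ with smooth generic fiber, over a smooth quasi-projective base of dimension $m=n-1$. We assume given a crepant resolution $\rho:Y\to J$ such that $g:Y\to S$ has one-dimensional fibers.

\begin{lemma}\label{lem:slice}
Let $m\geq3$, let $s\in S$ be a closed point, and let $S'$ be a general smooth hypersurface through $s$. Over a neighborhood of $s$, the map $Y_{S'}\to J_{S'}$ is a crepant resolution.
\end{lemma}

\begin{proof}
Write $J$ as $y^2=x^3+ax+b$. We first show that $a$ and $b$ cannot vanish at $s$ to orders at least $4$ and $6$. If they do, blow up $s$, let $t$ be a local equation of the exceptional divisor, and substitute $x=t^2x'$, $y=t^3y'$. In the new Weierstrass equation the locus $t=0$ is a prime divisor. Along it the generator $y^{-1}dx\wedge ds_1\wedge\dots\wedge ds_m$ of $\omega_Y$ has order $m-2$. But its center on $Y$ lies in the curve $Y_s$, which forces the order to be at least $m-1$.

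Consequently, for a general curve germ $B$ through $s$, the surface $J_B$ has Du Val singularities. The surface $Y_B$ is integral and Gorenstein, and its dualizing sheaf is pulled back from $J_B$. A component of the conductor on its normalization would have negative discrepancy over $J_B$. So $Y_B$ is normal, and it too has Du Val singularities.

Thus the tangent space of $Y_B$ has dimension two at all but finitely many points of $Y_s$, and dimension three at the others. The kernel of $dg^*:T_s^*S\to T_y^*Y$ accordingly has dimension at most one, respectively two. The union of these kernels over $y\in Y_s$ has dimension at most $2<m$. If the conormal direction of $S'$ avoids it, then $Y_{S'}$ is smooth along $Y_s$. It is crepant by adjunction.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $\cA$ be a maximal Cohen--Macaulay sheaf of algebras on $J$, and let $S^0\subset S$ be big. Let $\cB^0$ be an Azumaya algebra on $g^{-1}(S^0)$ with $\R\rho_*\cB^0=\cA$ over $S^0$. Then $\cB^0$ extends to an Azumaya algebra $\cB$ on $Y$ with $\R\rho_*\cB=\cA$.
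\end{proposition}

\begin{proof}
Let $\cB$ be the reflexive extension of $\cB^0$. Then $\rho_*\cB=\cA$. It suffices to prove that $\cB$ is locally free and that $R^1\rho_*\cB=0$, because a locally free algebra which is Azumaya in codimension one is Azumaya. Let $N\subset S$ be the closed set over which one of these properties fails. We use induction on $m$; there is nothing to prove for $m=1$.

\emph{Step 1: reduction to one point.} For a general hyperplane section $S'$, the space $Y_{S'}$ is smooth, $\cB|_{Y_{S'}}$ is reflexive, and the hypotheses hold over $S'$. By induction and Nakayama's lemma, $N\cap S'=\emptyset$. So $N$ is finite, and we may assume $N\subset\{s\}$.

Over the smooth locus of $J$ we have $\cB=\cA$, which is locally free. We are left with at most one singular point $w\in J_s$. Replace $J$ by the spectrum of its complete local ring at $w$, and $Y$ by its base change. Put $U=Y\setminus Y_w$. Then $\cB|_U$ is Azumaya, and
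\begin{equation}\label{eq:depth}
H^i(U,\cB)=H^{i+1}_w(\cA)=0\qquad\text{for }0<i<n-1.
\end{equation}
As $\cB$ is reflexive and $Y_w$ has codimension at least two, $H^1(Y,\cB)$ injects into $H^1(U,\cB)=0$. So $\R\rho_*\cB=\cA$, and only local freeness remains.

\emph{Step 2: the case $n=3$.} By duality and crepancy,
\[ \Ext^1_Y(\cB,\cO_Y)=\Ext^1_J(\cA,\cO_J)=0. \]
Coherent sheaves on $Y$ have no $H^2$, so this group surjects onto the space of sections of $\sExt^1(\cB,\cO_Y)$. That sheaf has finite length, hence is zero. A reflexive sheaf on a regular threefold has projective dimension at most one, so $\cB$ is locally free.

\emph{Step 3: the case $n\geq4$.} We use a Lefschetz argument in the style of \cite{SGA2}. The class of $\cB|_U$ extends to $Y$ by purity, and so vanishes by \ref{sub:artin}. Write $\cB|_U=\sEnd(\cE)$ for a vector bundle $\cE$ on $U$.

Choose $S'=\{t=0\}$ as in Lemma \ref{lem:slice}, and let $Y'$ and $U'$ be the loci $t=0$. By induction, $\cB|_{U'}$ extends to an Azumaya algebra on $Y'$. This has the form $\sEnd(\cE')$, by \ref{sub:artin}. The bundles $\cE'$ and $\cE$ differ on $U'$ by a line bundle, which extends to the regular scheme $Y'$. We may thus assume $\cE'|_{U'}=\cE|_{U'}$. Since $H^2$ vanishes on $Y'$, the bundle $\cE'$ lifts to all its infinitesimal neighborhoods. By Grothendieck's existence theorem it lifts to a vector bundle $\cF$ on $Y$.

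Put $\cG=\sHom(\cF|_U,\cE)$. By \eqref{eq:depth} for $i=1,2$,
\[ H^1(U',\cG|_{U'})=H^1(U',\cB|_{U'})=0. \]
So $t$ acts surjectively on $H^1(U,\cG)$. The complement of $j:U\to Y$ has codimension at least three, so $j_*\cG$ and $R^1j_*\cG$ are coherent \cite[VIII, 2.3]{SGA2}. Hence $H^1(U,\cG)$ is finitely generated, and it vanishes by Nakayama's lemma.

The identity of $\cE|_{U'}$ therefore lifts to a map $\varphi:\cF|_U\to\cE$. The closure of the divisor $\det\varphi=0$ is Cartier. It meets $Y'$ only inside $Y_w$, which has codimension at least two in $Y'$. So it misses $Y'$, and by properness it is empty. Thus $\varphi$ is an isomorphism, and $\cB=\sEnd(\cF)$.
\end{proof}

\subsection{}
We return to the situation of Theorem \ref{thm:twisted}, with $f$ split, and construct $\cB^0$. Over each divisorial component of the discriminant choose a component of the fiber which is geometrically irreducible and of multiplicity one. Remove the other components from the smooth locus of $f$. Over a big open set $S^0$, we obtain an open subset $X^0\subset X$ which is smooth over $S^0$ with nonempty irreducible fibers.

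Let $e$ be an \'etale local section of $X^0\to S^0$, and put $N_e=\Phi(\cO_e)$. For a stable sheaf $E$ on $X_s$,
\[ \R\Hom(N_e,\Phi(E)[1])=H^0(E\otimes\cO_e(e)). \]
This lies in degree zero, so $N_e$ is a locally projective $\cA$-module. Its dimension is the multiplicity of $E$ along $X^0_s$, which does not depend on $e$. A projective module over a semilocal algebra is determined by its maps to the simple modules. Hence, \emph{locally on $J$, the isomorphism class of $N_e$ does not depend on $e$}. This is where splitness is used.

Over a smooth fiber the dimension above is one, so $N_e$ has rank $d$ over $\cO_J$. The map $\cA\to\sEnd_{\cO_J}(N_e)^{\mathrm{op}}$ is thus an isomorphism where $\cA$ is Azumaya. By reflexivity it is an isomorphism everywhere.

Let $\cN_e=\rho^*N_e/\text{torsion}$. Over a point of codimension one of $S$, the map $\rho$ is the minimal resolution of Du Val singularities, and $N_e$ is reflexive. By Artin and Verdier \cite[1.1]{AV}, $\cN_e$ is then locally free and $R^1\rho_*\cN_e^\vee=0$. After shrinking $S^0$, keeping it big, this holds over all of $S^0$.

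As $\cN_e$ is relatively globally generated, $\sEnd(\cN_e)$ is locally over $J$ a quotient of a sum of copies of $\cN_e^\vee$. So $R^1\rho_*\sEnd(\cN_e)=0$. The torsion-free sheaf $\rho_*\sEnd(\cN_e)$ contains the reflexive sheaf $\sEnd(N_e)$ and agrees with it in codimension one, so the two are equal.

View $\sEnd(\cN_e)^{\mathrm{op}}$ as a subalgebra of the generic stalk of $\cA$. It depends only on the local isomorphism class of the $\cA$-module $N_e$. These subalgebras therefore descend to an Azumaya algebra $\cB^0$ on $g^{-1}(S^0)$ with $\R\rho_*\cB^0=\cA$. By Lemma \ref{lem:equidim} and Proposition \ref{prop:extend}, it extends to an Azumaya algebra $\cB$ on $Y$ with $\R\rho_*\cB=\cA$. The class of $\cB$ extends $\alpha$.

\subsection{}
It remains to see that $\R\rho_*:\D(Y,\cB)\to\D(J,\cA)$ is an equivalence. We argue as in \cite{BKR,VdB}, and we may take $J$ affine with $\omega_J$ trivial. Since $\cA$ has finite global dimension, the left adjoint $-\otimes^{\mathbf L}_{\cA}\cB$ is defined on $\D(J,\cA)$. It is fully faithful because $\R\rho_*\cB=\cA$. So its image and the kernel of $\R\rho_*$ form a semiorthogonal decomposition of $\D(Y,\cB)$.

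By duality and crepancy, $\R\Hom(E,E')$ and $\R\Hom(E',E)$ are dual over $\cO_J$. The decomposition is therefore orthogonal. The simple $\cB$-module at a point of $Y$ is indecomposable and has nonzero direct image, so it lies in the image of the left adjoint. An object of the kernel is orthogonal to all these modules, and so is zero.

The resulting equivalence $\D(Y,\alpha)\cong\D(X)$ takes each twisted skyscraper to a semistable sheaf, by Theorem \ref{thm:order}. Its kernel is therefore a twisted sheaf, flat over $Y$ \cite[4.3]{Bri1}. Over the generic point of $S$ it is the twisted Poincar\'e bundle. This proves sufficiency in Theorem \ref{thm:twisted}. \qed

\section{Ogg--Shafarevich theory; threefolds and examples}

\subsection{}
By a \emph{smooth proper model of the Jacobian} we mean a smooth connected algebraic space $Y$, proper over $S$, with generic fiber $J_K$. No minimality is assumed.

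\begin{proposition}\label{prop:necessary}
Let $Y$ be a smooth proper model of the Jacobian, let $\beta\in\Br(Y)$, and suppose there is an $S$-linear equivalence $\D(X)\cong\D(Y,\beta)$. Then $f$ is split. If $Y\to S$ has one-dimensional fibers, or if $n=3$, then $f$ is also locally soluble.
\end{proposition}

\begin{proof}
\emph{The generic fiber.} Over $\bar K$ the equivalence identifies the points of $X_{\bar K}$, up to shift, with the simple sheaves on $J_{\bar K}$ of some fixed rank $r$ and degree. If $r=0$, then $X_K\cong J_K$. If $r>0$, the kernel is a shifted twisted vector bundle. By Atiyah \cite{Ati}, the determinant is a bijection from the simple bundles in question to the line bundles of the same degree. In either case, $X_K$ is isomorphic to a component $Q$ of the Picard scheme of $\gamma$-twisted line bundles on $J_K$, where $\gamma=\beta^r\in\Br(Y)$.

\emph{Local solubility.} Let $R$ be a strict henselization of $S$ over which $Y$ has one-dimensional fibers, with fraction field $K'$. By \ref{sub:artin} there is a $\gamma$-twisted line bundle $\cM$ on $Y_R$. After tensoring with a multiple of the closure of the origin of $J_K$, it defines a point of $Q(K')=X(K')$.

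\emph{Splitness.} Take for $R$ the strict henselization at a point of codimension one, and let $H$ be the absolute Galois group of that point. Let $I$ be the set of components of the closed fiber of $Y_R$. The multidegrees of the ordinary line bundles $h^*\cM\otimes\cM^{-1}$, for $h\in H$, form a cocycle with values in the permutation module $\Z^I$. We have $H^1(H,\Z^I)=0$, and $\Pic(Y_R)\to\Z^I$ is onto. So we can change $\cM$ to make all these multidegrees zero. Tensoring with a multiple of the closure of the origin preserves this property, so we may again assume that $\cM$ defines a point $q\in Q(K')$.

By Raynaud's theorem \cite[9.5/4]{BLR}, a line bundle of multidegree zero on $Y_R$ gives a section of the identity component of the N\'eron model. Thus every $h(q)-q$ lies in the identity component. Now $X_R$ is the minimal regular model of $Q_{K'}$, so its smooth locus is a torsor under the N\'eron model. Hence $q$ and all its conjugates specialize to the same component of the closed fiber. This component has multiplicity one and is stable under $H$.

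\emph{Threefolds.} Let $n=3$, and suppose that a divisor $E\subset Y$ is contracted to a point of $S$. Then $E\cdot\ell\neq0$ for some curve $\ell$ in the same fiber. Indeed, pull $E$ back to a projective resolution of $Y$ and restrict it to a general very ample surface. This gives a nonzero divisor contracted by a generically finite map of surfaces, so its self-intersection is negative.

Let $\cB$ be an Azumaya algebra representing $\beta$. Then
\[ \chi_{\cB}(\cB|_E,\cB|_\ell)=-\operatorname{rank}(\cB)\,E\cdot\ell\neq0. \]
By $S$-linearity, both modules correspond to complexes supported on a fiber of $f$. By Riemann--Roch, the Euler pairing of two complexes supported on a proper curve in a smooth threefold is zero. This contradiction shows that $Y\to S$ has one-dimensional fibers.
\end{proof}

This completes the proof of Theorem \ref{thm:twisted}.

\begin{theorem}\label{thm:three}
Let $n=3$. The following are equivalent:
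\begin{enumerate}
\item there are a smooth proper model $Y$ of the Jacobian, a class $\beta\in\Br(Y)$, and an $S$-linear equivalence $\D(X)\cong\D(Y,\beta)$;
\item $f$ is locally soluble and split.
\end{enumerate}
In that case $J$ has crepant resolutions, and $\D(X)\cong\D(\bJ,\alpha)$ for every crepant resolution $\bJ$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:twisted} and Proposition \ref{prop:necessary}, we only need to construct a crepant resolution when $f$ is locally soluble. As $J$ has canonical singularities, it has a projective crepant $\Q$-factorial terminal model $Y$ \cite[Section 6.3]{KM}. The singular points of $Y$ lie over finitely many points $s\in S$.

For each such $s$, choose an \'etale neighborhood $U$ over which $f$ has a rational section. Let $Y'$ be a projective crepant $\Q$-factorial terminal model of $J_U$. Then $Y'$ and $X_U$ are birational minimal models over $U$. They are connected by flops, which preserve smoothness in dimension three \cite{Kol2}. So $Y'$ is smooth.

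Away from finitely many fibers, both $Y'$ and $Y_U$ are the minimal resolution of the transversal Du Val singularities of $J_U$. Shrink $U$ so that it has a single point over $s$, and so that $Y'=Y_U$ away from that point. Gluing each $Y'$ to $Y$ in place of the fiber over $s$ produces a smooth algebraic space, proper and crepant over $J$.
\end{proof}

\subsection{}
For threefolds, equidimensionality can be arranged without changing the derived category. The geometric part of the argument goes back to Grassi \cite{Gra}.

\begin{corollary}\label{cor:nonflat}
Let $X$ be a smooth quasi-projective threefold, and let $X\to S$ be a projective surjection onto a normal quasi-projective surface, with generic fiber a geometrically connected curve of genus one. Assume only that $K_X$ is nef over $S$. Then $\D(X)\cong\D(J,\cA)$, with $J$ and $\cA$ as in Theorem \ref{thm:order} over a projective birational modification of $S$.
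\end{corollary}

\begin{proof}
We use the minimal model program and log abundance for threefolds \cite{KM,KMM}. Replacing $S$ by the relative canonical model, we may assume that $K_X$ is numerically trivial over $S$. Suppose a divisor is contracted to $s\in S$. Pull back a linear system whose only base point is $s$, and write it as $|H|+E$ with $H$ movable and $E\neq0$ fixed.

Run the $(K_X+\epsilon H)$-program over $S$. It consists of flops, and ends with a smooth threefold $X'$ on which $H$ is relatively semiample. So $H$ defines maps $X'\to S'\to S$, with $S'\to S$ birational. The latter is not an isomorphism, since $E$ is not numerically trivial over $S$, as in the proof of Proposition \ref{prop:necessary}. Thus the relative Picard number drops. After finitely many repetitions we reach a minimal genus one fibration. Flops of smooth threefolds preserve the derived category \cite{Bri2,VdB}, so Theorem \ref{thm:order} applies.
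\end{proof}

\subsection{}
Neither condition in Theorem \ref{thm:three}(2) implies the other. Let $q_1,q_2$ be binary quartics with no common zero, spanning a pencil whose general member has distinct roots. Then
\[ X=\{y^2=t\,q_1(x_0,x_1)+u\,q_2(x_0,x_1)\}\subset\mathbf P(1,1,2)\times\mathbf A^2_{t,u} \]
is smooth, and is a minimal genus one fibration over $\mathbf A^2$.

For general $q_1,q_2$, all fibers away from the origin are integral, so $f$ is split. The fiber over the origin is a double line. No divisor can have degree one on it, so $f$ is not locally soluble.

Now take $q_1=x_0^4+x_1^4$ and $q_2=x_0^2x_1^2$, and remove the origin from the base. The discriminant is a smooth curve, and all singular fibers are of type $I_2$. In particular $f$ has sections \'etale locally. But over $t=0$ the components $y=\pm\sqrt u\,x_0x_1$ are conjugate, so $f$ is not split.

In both cases $\D(X)\cong\D(J,\cA)$, while no twisted smooth model of the Jacobian is $S$-linearly derived equivalent to $X$.

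\subsection{}\label{ex:four}
In dimension four, the two conditions no longer guarantee a crepant resolution. Consider
\[ y^2=s\,x_0^4+u\,x_0^2x_1^2+t\,x_1^4 \]
over the open set $u(u^2-4st)\neq0$ of $\mathbf A^3$. The total space is smooth. The fibers are integral, except for fibers of type $I_2$ over the curve $s=t=0$. So $f$ is locally soluble and split.

The Jacobian is $y^2=(x+u)(x^2-4st)$. Viewed as a threefold over $\C(u)$, it has an ordinary double point at $x=y=s=t=0$. A crepant resolution would single out one of the two rulings of the tangent cone, invariantly under the Galois group of $\C(u)$. But the planes $s=0$, $y=\pm\sqrt u\,x$ in that cone are conjugate and belong to opposite rulings. So $J$ has no crepant resolution, even as an algebraic space, although Theorem \ref{thm:order} still applies.

\end{document}
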